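\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand\RR{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\DD{\mathcal{D}}
\newcommand\KK{\mathcal{K}}
\newcommand\HH{\mathcal{H}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{citethm}{Theorem}
\newtheorem*{rem}{Remark}
\newtheorem{Def}{Definition}

\title{Morawetz Inequalities for Lipschitz Metrics and Global Regularity for Coupled Schr\"odinger Systems on Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove global existence and uniqueness of regular solutions, for data of any size, for the Maxwell--Schr\"odinger and Maxwell--Pauli systems on a smooth bounded domain of $\RR^3$ and on $\RR^3$. For the Zakharov system on such a domain, we show that a regular solution can blow up only in the energy norm, and is global below the ground state. The proofs rest on a weighted space-time inequality for the Schr\"odinger equation with a Lipschitz metric.
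\end{abstract}

\section{Introduction}
Let $\Omega$ be a bounded domain of $\RR^3$ with smooth boundary and unit normal $\nu$. We study two systems in which a Schr\"odinger field is coupled to a wave. The first describes a charged particle in a cavity with perfectly conducting walls:
\begin{equation}\label{MP}
\left\{\begin{array}{l}
i\partial_tu=K[A]u+\phi u,\qquad -\Delta\phi=|u|^2,\\
\partial_t^2A-\Delta A=\PP J,\qquad \dv A=0,\\
u=0,\quad \phi=0,\quad \nu\times A=0\quad\text{on }\RR\times\partial\Omega .
\end{array}\right.
\end{equation}
Here $u$ has values in $\mathbb C^2$, $A$ is a real vector field, and $\PP$ is the orthogonal projection onto $X^0=\{A\in L^2:\dv A=0\}$. With $D_A=\nabla-iA$, $B=\curl A$, the Pauli matrices $\sigma$ and a constant $\gamma\in[0,1]$,
$$K[A]=-D_A^2-\gamma\,\sigma\cdot B,\qquad J=2\im(u^*D_Au)+\gamma\curl(u^*\sigma u).$$
The case $\gamma=0$ is the Maxwell--Schr\"odinger system, and $\gamma=1$ is the Maxwell--Pauli system. In (\ref{MP}) we also allow $\Omega=\RR^3$, with $\phi$ the Newtonian potential. The second system is Zakharov's model of Langmuir waves \cite{Za}:
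\begin{equation}\label{Z}
\left\{\begin{array}{l}
i\partial_tu+\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2,\\
u=0,\quad n=0\quad\text{on }\RR\times\partial\Omega .
\end{array}\right.
\end{equation}

We write $\|\cdot\|$ and $\|\cdot\|_p$ for the $L^2$ and $L^p$ norms in space, and set
$$\DD=H^2\cap H^1_0,\qquad X^k=\{A\in H^k\cap X^0:\ \nu\times A=0\text{ on }\partial\Omega\},\quad k=1,2.$$
A solution on a time interval $I$ is called \emph{regular} if $u\in C(I,\DD)\cap C^1(I,L^2)$ and
$$A\in C(I,X^2)\cap C^1(I,X^1),\quad\text{respectively}\quad n\in C(I,H^1_0)\cap C^1(I,L^2).$$
Let $N(t)$ be $1+\|u\|_{H^2}+\|A\|_{H^2}+\|A_t\|_{H^1}$, respectively $1+\|u\|_{H^2}+\|n\|_{H^1}+\|n_t\|$. The question is whether $N(t)$ can become infinite while the energy norm stays bounded.

In the whole space the answer is known for two of these systems. For (\ref{MP}) with $\gamma=0$, global weak solutions were constructed by Guo, Nakamitsu and Strauss \cite{GNS} and global regular ones by Nakamura and Wada \cite{NW}. Bejenaru and Tataru \cite{BT} then proved wellposedness in the energy space. For (\ref{Z}), weak solutions go back to Sulem and Sulem \cite{SS} and the local $H^2$ theory to Ozawa and Tsutsumi \cite{OT}. Bourgain and Colliander \cite{BoC} proved wellposedness in the energy space, and so global regularity for small data. All the global regularity results just quoted use dispersion in $\RR^3$.

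The other cases are less well understood. On a bounded domain, (\ref{MP}) with $\gamma=0$ has global weak solutions \cite{MCHL}. For $\gamma=1$, Kieffer \cite{Ki} constructed global weak solutions on $\RR^3$, for many particles and with nuclei. The Zakharov system has global regular solutions for small mass in the plane \cite{AA} and on planar domains \cite{OTo}. On the torus $\mathbb T^3$, the local theory of \cite{Kis} stops above the energy space. To our knowledge, global regularity was open for both systems on bounded domains of $\RR^3$, and for $\gamma=1$ on $\RR^3$ as well.

Here is the difficulty. Suppose the energy norm is of size $1$. Each system has a second energy of size $N^2$, whose time derivative contains $N\|A_t\cdot\nabla u\|$ or $\int n_t|\nabla u|^2$. Sobolev's inequality bounds these terms by $N^{5/2}$, and we need $N^2$ on average in time. Anton \cite{An} obtained Strichartz inequalities on domains by reflecting across the boundary, regularizing the resulting Lipschitz metric, and summing over short time intervals. Her loss of derivatives was later reduced by Blair, Smith and Sogge \cite{BSS}. Combined with Sobolev's inequality for $A_t$, these results still leave $N^{9/4+\epsilon}$ and $N^{13/6}$ in the first term, even if the potentials are ignored.

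We follow Anton's scheme, but we prove a different inequality for the Lipschitz metric. It expresses that a Schr\"odinger wave at frequency $N$ is much faster than a classical wave, so that the two overlap only briefly. The classical wave enters only through its local energy.

\begin{Def}
Let $I=[t_0,t_1]$. A function $e\ge0$ in $C(I,L^1(\Omega))$ is a \emph{density}, with flux $S$ and source $h$, if
$$\Big[\int_\Omega e\chi\Big]_{t_0}^{t_1}=\int_I\int_\Omega\big(e\,\partial_t\chi+S\cdot\nabla\chi+h\chi\big)$$
for all $\chi\in C^1(I\times\overline\Omega)$ bounded with their first derivatives. We set
$$\|e\|_*=\sup_I\big(\|e\|_1+\|S\|_1\big)+\int_I\|h\|_1\,dt .$$
\end{Def}

Thus $\partial_te+\dv S=h$, with no flux through the boundary. Repeated indices are summed.

\begin{thm}\label{LipThm}
Let $g=(g^{jk})$ be a real symmetric matrix on $\RR^3$ with $c_0\le g\le c_0^{-1}$ and $|\nabla g|\le c_0^{-1}$. Let $|I|\le1$, let $A\in C(I,H^1\cap W^{1,6})\cap C^1(I,H^1)$ be real, and put $D_j=\partial_j-iA_j$, $L_A=D_jg^{jk}D_k$. Suppose that $v\in C(I,H^1)$ solves $i\partial_tv+L_Av=f\in C(I,L^2)$, and set
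$$\KK(v)=\sup_I\|v\|\|Dv\|+\int_I\Big(\|Dv\|\big(\|Dv\|+\|f\|+\|(\curl A)v\|\big)+\int|A_t||v|^2\Big)dt .$$
Then for every density $e$ on $I\times\RR^3$ and every $\delta>0$,
$$\int_I\int e|v|^2+\frac1\delta\int_I\iint_{|x-y|<\delta}e(t,y)|Dv(t,x)|^2\le C(c_0)\|e\|_*\,\KK(v).$$
\end{thm}

Reflection gives two consequences. In both, $\Omega$ is a smooth bounded domain or $\RR^3$.

\begin{thm}\label{DomThm}
Let $|I|\le1$, $w\in C(I,\DD)\cap C^1(I,L^2)$ and $f=i\partial_tw+\Delta w$. For every density $e$ on $I\times\Omega$ and $0<\delta\le1$,
\begin{multline*}
\int_I\int e|w|^2+\frac1\delta\int_I\iint_{|x-y|<\delta}e(t,y)|\nabla w(t,x)|^2\\
\le C\|e\|_*\Big(\sup_I\|w\|\|w\|_{H^1}+\int_I\big(\|w\|_{H^1}^2+\|f\|^2\big)dt\Big).
\end{multline*}
\end{thm}

\begin{thm}\label{GradThm}
Let $M,N\ge1$ and $|I|\le1/N$. Let $u\in C(I,\DD)\cap C^1(I,L^2)$ solve
$$i\partial_tu+D_A^2u=nu+G .$$
Here $A\in C(I,H^2)\cap C^1(I,H^1)$ is real, divergence free and tangent to $\partial\Omega$, the potential $n\in C(I,H^1)\cap C^1(I,L^2)$ may be matrix valued, and $G\in C(I,H^1_0)$. Assume that on $I$
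\begin{gather*}
\|u\|_{H^1}+\|A\|_{H^1}+\|n\|\le M,\\
\|u\|_{H^2}+\|A\|_{H^2}+\|A_t\|_{H^1}+\|n\|_{H^1}+\|n_t\|+\|G\|_{H^1}\le MN .
\end{gather*}
Then every density $e$ satisfies
\begin{equation}\label{grad}
\int_I\int_\Omega e\,|\nabla u|^2\le C(M)\,N\,\|e\|_* .
\end{equation}
\end{thm}

Sobolev's inequality alone does not bound the left side of (\ref{grad}), since $\nabla u$ need not be bounded. The factor $N$ is exactly what the second energy requires, and we obtain our main results.

\begin{thm}\label{MPThm}
Let $\Omega$ be a smooth bounded domain or $\RR^3$, and let $0\le\gamma\le1$. For all data $(u,A,A_t)|_{t=0}\in\DD\times X^2\times X^1$, system (\ref{MP}) has a unique regular solution, defined for all $t\in\RR$. If $\Omega$ is bounded and $\partial\Omega$ is connected, then $N(t)\le Ce^{C|t|}$, with $C$ depending on the data.
\end{thm}

Let $Q$ be the positive radial $H^1(\RR^3)$ solution of $-\Delta Q+Q=Q^3$. The energy of (\ref{Z}) is
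$$E_Z=\|\nabla u\|^2+\int n|u|^2+\tfrac12\|n\|^2+\tfrac12\|\nabla(-\Delta)^{-1}n_t\|^2 .$$

\begin{thm}\label{ZThm}
Let $\Omega$ be a smooth bounded domain. For all data $(u_0,n_0,n_1)\in\DD\times H^1_0\times L^2$, system (\ref{Z}) has a unique maximal regular solution. If its interval of existence has a finite endpoint, then $\|\nabla u(t)\|$ is unbounded near that endpoint. If
$$\|u_0\|^2E_Z<\|Q\|^4\qquad\text{and}\qquad\|u_0\|\|\nabla u_0\|<\|Q\|\|\nabla Q\|,$$
then the solution is global and $N(t)\le Ce^{C|t|}$.
\end{thm}

\begin{rem}
The reflection and the regularization of the metric are taken from \cite{An}, which builds on \cite{BaCh} and on the semiclassical time intervals of \cite{BGT}. Short time intervals were also used in \cite{NW}. Our multiplier is that of Morawetz and of Lin and Strauss \cite{LS}; for its magnetic form see \cite{FV}. Averaging its center against a density is the idea of the interaction estimates of \cite{CKSTT}. These were brought to domains by Planchon and Vega \cite{PV} and Planchon \cite{Pl}, and to variable coefficients by Ifrim and Tataru \cite{IT}. Second energies for (\ref{Z}) appear in \cite{SS,AA,OTo}. The step we add is to weight a corrected gradient of $u$ by the local energy of the \emph{differentiated} wave, in the reflected metric.
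\end{rem}

Section \ref{NL} derives Theorems \ref{MPThm} and \ref{ZThm} from the linear estimates. Section \ref{dbl} reduces these estimates to Theorem \ref{LipThm}, which is proved in Section \ref{Lip}.

\section{Proof of the global existence theorems}\label{NL}
We treat positive times; negative times are handled in the same way. We write $\langle a,b\rangle=\int a\cdot\bar b$, and use the standard inequalities
\begin{gather}
\|f\|_\infty+\|\nabla f\|_3\lesssim\|f\|_{H^1}^{1/2}\|f\|_{H^2}^{1/2},\qquad\|\nabla f\|_4^2\lesssim\|f\|_{H^1}^{1/2}\|f\|_{H^2}^{3/2},\label{Ag}\\
\|\phi\|_\infty+\|\nabla\phi\|_3\lesssim\|f\|_{H^1}\|h\|_{H^1},\qquad\|\phi\|_6\lesssim\|fh\|_{6/5}\quad\text{for }\phi=(-\Delta)^{-1}(fh).\label{pot}
\end{gather}
The operator $\curl\curl=-\Delta$ is nonnegative and self-adjoint on $X^0$, with domain $X^2$ and form domain $X^1$. On these spaces,
$$\|A\|_{H^2}\approx\|\Delta A\|+\|A\|,\qquad \|A\|_{H^1}\approx\|\curl A\|+\|A\|.$$
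If $\Omega$ is bounded and $\partial\Omega$ is connected, then $\|A\|\lesssim\|\curl A\|$ on $X^1$. See \cite{ABDG} for these facts. The projection $\PP=1-\nabla\Delta^{-1}\dv$, with $\Delta$ the Dirichlet Laplacian, maps $H^1_0$ boundedly into $X^1$, and $\curl\PP=\curl$. Note that $J\in H^1_0$ when $u\in\DD$ and $A\in X^2$.

For a real divergence free field $\beta\in H^1$, the operator $\Lambda(\beta)=2i\beta\cdot\nabla-\gamma\sigma\cdot\curl\beta$ is symmetric on $\DD$, and
\begin{equation}\label{Lam}
K[A]=-\Delta+\Lambda(A)+|A|^2,\qquad\int J\cdot\beta=-\big\langle(\Lambda(\beta)+2A\cdot\beta)u,u\big\rangle .
\end{equation}
In both systems $i\partial_tu=H(t)u$ with $H=-\Delta+W$. Here $W=\Lambda(A)+|A|^2+\phi$ for (\ref{MP}) and $W=n$ for (\ref{Z}).

\begin{citethm}[Kato \cite{Ka}]
Let $H(t)$ be self-adjoint with domain $\DD$, and let $t\mapsto H(t)$ be $C^1$ with values in the bounded operators from $\DD$ to $L^2$. Then $i\partial_tu=H(t)u$ has a unique solution in $C(I,\DD)\cap C^1(I,L^2)$ for each initial value in $\DD$.
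\end{citethm}

Applying the $L^2$ identity to difference quotients in time, we see that such a solution satisfies
\begin{equation}\label{ut}
\frac{d}{dt}\|u_t\|^2=2\im\langle H_tu,u_t\rangle .
\end{equation}

We shall use the following densities.
\begin{itemize}
\item If $\Gamma\in C^1(I,L^2)$, then $e=|\Gamma|^2$ is a density with $S=0$ and $h=\partial_t|\Gamma|^2$.
\item If $n\in C(H^1_0)\cap C^1(L^2)$ and $n_{tt}-\Delta n=F\in C(L^2)$, then $e=n_t^2+|\nabla n|^2$ is a density with $S=-2n_t\nabla n$ and $h=2n_tF$.
\item If $\alpha\in C(X^2)\cap C^1(X^1)$ and $\alpha_{tt}-\Delta\alpha=F\in C(X^1)$, then $e=|\alpha_t|^2+|\curl\alpha|^2$ is a density with $S=-2\alpha_t\times\curl\alpha$ and $h=2\alpha_t\cdot F$. So is the same expression with $\alpha,F$ replaced by $\curl\alpha,\curl F$.
\end{itemize}
To check the last two items, first truncate the solution spectrally. Then $n_t$, $\nu\times\alpha_t$ and $\nu\times\curl\curl\alpha$ vanish on $\partial\Omega$, so $S\cdot\nu=0$. Then remove the truncation. In every case $|S|\le e$.

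\begin{prop}[local existence]\label{LE}
Both systems have a regular solution on $[0,T]$, where $T>0$ depends only on an upper bound for $N(0)$.
\end{prop}

\begin{proof}
Apply to the data and to the nonlinear terms the spectral projections $\Pi_m$, onto frequencies at most $m$, of the Dirichlet Laplacian and of $\curl\curl$. This gives an ordinary differential equation, for which $\|u\|$ is conserved and $\frac d{dt}\|u_t\|\le\|H_tu\|$. By the Gagliardo--Nirenberg inequalities and (\ref{pot}),
$$\|Wu\|\le\tfrac12\|\Delta u\|+P,$$
where $P$ is a polynomial in $\|u\|$ and $\|A\|_{H^1}$, or in $\|u\|$ and $\|n\|$. Hence $\|\Delta u\|\le2\|u_t\|+2P$.

Let $y$ be $N(t)$ with $\|u\|_{H^2}$ replaced by $\|u\|+\|u_t\|$. The quantities $\|H_tu\|$, $\|\PP J\|_{H^1}$ and $\|\Delta|u|^2\|$ are bounded by polynomials in $y$. With the energy inequality for the wave equation we get $y(t)\le Cy(0)+C\int_0^ty^k$ for some $k$, uniformly in $m$. So $N$ and $\|u_t\|$ are bounded on an interval $[0,T]$ of the required kind.

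By weak compactness and local strong compactness, a subsequence converges to a solution with $N(t)$ and $\|u_t\|$ bounded. The source of its wave equation is bounded in $X^1$, respectively $L^2$. By Duhamel's formula, $A$ or $n$ therefore has the required continuity. For (\ref{MP}), the identity $\partial_t|u|^2=-\dv J$ gives
\begin{equation}\label{phit}
\nabla\phi_t=(1-\PP)J\in C([0,T],L^2),
\end{equation}
so $\phi\in C^1([0,T],L^6)$. Kato's theorem now applies to $H(t)$. The solution it provides equals $u$, because the $L^2$ norm of their difference is constant.
\end{proof}

The next lemma is proved in Section \ref{dbl}.

\begin{lem}\label{BS}
For $\alpha\in X^2$ and $x\in\Omega$,
$$|\alpha(x)|\lesssim\int_{\Omega\cap\{|x-y|<1\}}\frac{|\curl\alpha(y)|}{|x-y|^2}\,dy+\|\alpha\|_{H^1}.$$
\end{lem}

\begin{prop}[uniqueness]\label{Uq}
Two regular solutions with the same data coincide.
\end{prop}

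\begin{proof}
Primes denote the second solution, and $w=u-u'$. Constants may depend on bounds for both solutions on a compact time interval.

\emph{Step 1: the difference for (\ref{MP}).} Put
$$\alpha=A-A',\qquad F=\Lambda(\alpha)+(A+A')\cdot\alpha,\qquad G=\phi u-\phi'u',$$
so that $iw_t=K[A']w+Fu+G$. Let $d^2=\|w\|_{H^1}^2+\|\alpha\|_{H^1}^2+\|\alpha_t\|^2$. Sobolev's inequality and (\ref{pot}) give
$$\|Fu\|+\|G\|_{H^1}+\|J-J'\|+\|iw_t+\Delta w\|+\|w_t\|_{H^{-1}}\lesssim d .$$
Define
$$\HH_0=\langle K[A']w,w\rangle+2\re\langle Fu,w\rangle+\tfrac12\|\alpha_t\|^2+\tfrac12\|\curl\alpha\|^2 .$$
Since $2\re\langle K[A']w+Fu,w_t\rangle=-2\re\langle G,w_t\rangle=O(d^2)$, we have
$$\frac{d\HH_0}{dt}=\langle\Lambda(A_t')w,w\rangle+2\re\langle\Lambda(\alpha_t)u,w\rangle+2\re\langle u_t,Fw\rangle+\int\alpha_t\cdot(J-J')+O(d^2).$$
By (\ref{Lam}), the integral equals $-2\re\langle\Lambda(\alpha_t)u,w\rangle+\langle\Lambda(\alpha_t)w,w\rangle+O(d^2)$. Therefore
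$$\frac{d\HH_0}{dt}=\langle\Lambda(A_t)w,w\rangle+2\re\langle u_t,Fw\rangle+O(d^2).$$
The first term is $O(d^2)$, because $A_t\in H^1$. Set $\HH=\HH_0+\|\alpha\|^2+C_0\|w\|^2$ with $C_0$ large, and $e=|\alpha_t|^2+|\curl\alpha|^2$. Then, on any interval $I$ of length at most $1$,
\begin{equation}\label{diff}
\begin{gathered}
\HH\approx d^2,\qquad\Big|\frac{d\HH}{dt}\Big|\lesssim d^2+\|e^{1/2}w\|+\|\alpha\cdot\nabla w\|,\\
\|iw_t+\Delta w\|\lesssim d,\qquad\|e\|_*\lesssim\sup_Id^2 .
\end{gathered}
\end{equation}

\emph{Step 2: the difference for (\ref{Z}).} Put
$$m=n-n',\qquad z=(-\Delta)^{-1}m_t,\qquad r=|u|^2-|u'|^2=2\re(u\bar w)-|w|^2 .$$
Then $iw_t+\Delta w=n'w+mu$ and $z_t=-m-r$. Hence $e=m^2+|\nabla z|^2$ is a density with $S=2m\nabla z$ and $h=-2\nabla z\cdot\nabla r$. For
$$\HH_0=\|\nabla w\|^2+\int n'|w|^2+2\re\langle mu,w\rangle+\tfrac12\int e,$$
the same computation gives $d\HH_0/dt=\int n_t|w|^2+2\re\langle mu_t,w\rangle$. So (\ref{diff}) holds with $\alpha=0$, $d^2=\|w\|_{H^1}^2+\int e$ and $\HH=\HH_0+C_0\|w\|^2$.

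\emph{Step 3: iteration.} We argue in the manner of Yudovich \cite{Yu}. Fix an integer $L\ge1$ and $0<\eta\le1$. Let
$$d_L^2=d^2+L^2\|w\|^2,\qquad I=[s,s+\eta/L],\qquad \bar d=\sup_Id_L .$$
By (\ref{diff}), the right side in Theorem \ref{DomThm} is $O(\bar d^4/L)$. In Lemma \ref{BS}, split the integral into dyadic shells and a ball of radius $2^{-L}$. H\"older's inequality gives
$$|\alpha(x)|\lesssim\sum_{k=0}^{L-1}\Big(2^k\int_{|x-y|<2^{-k}}e\,dy\Big)^{1/2}+2^{-L/2}\|\curl\alpha\|_6+d .$$
Apply Theorem \ref{DomThm} with each $\delta=2^{-k}$, and then the Cauchy--Schwarz inequality in time:
\begin{align*}
\int_I\big(\|e^{1/2}w\|+\|\alpha\cdot\nabla w\|\big)dt&\lesssim\Big(\frac\eta L\Big)^{1/2}L\,\frac{\bar d^2}{L^{1/2}}+\eta\big(2^{-L/2}+\bar d\big)\bar d\\
&\lesssim\eta^{1/2}\bar d^2+2^{-L}.
\end{align*}
Also $L\|w(t)\|\le L\|w(s)\|+C\eta\bar d$ on $I$. Integrating (\ref{diff}) yields
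$$\bar d^2\lesssim d_L(s)^2+\eta^{1/2}\bar d^2+2^{-L}.$$
For a small $\eta$ independent of $L$, it follows that $\bar d^2\le C_1(d_L(s)^2+2^{-L})$, with $C_1\ge1$ independent of $L$.

Since $d_L(0)=0$, after $k$ steps we have $d^2\le(2C_1)^k2^{-L}$ on $[0,k\eta/L]$. Choose $\theta>0$ with $(2C_1)^\theta<2$, take $k=\lfloor\theta L\rfloor$, and let $L\to\infty$. Then $d=0$ on $[0,\theta\eta)$. Repeating the argument covers the whole interval.
\end{proof}

Let $M(t)$ be $\|u\|_{H^1}+\|A\|_{H^1}+\|A_t\|$ for (\ref{MP}), and $\|u\|_{H^1}+\|n\|$ for (\ref{Z}).

\begin{prop}[conservation laws]\label{Cons}
For a regular solution of (\ref{MP}), $M(t)$ is bounded on bounded time intervals. The bound is uniform in time if $\Omega$ is bounded and $\partial\Omega$ is connected. For (\ref{Z}), $M(t)$ is bounded as long as $\|\nabla u\|$ is, and it is uniformly bounded under the two inequalities of Theorem \ref{ZThm}.
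\end{prop}

\begin{proof}
The mass $\|u\|^2$ is conserved, and $\frac d{dt}\langle Hu,u\rangle=\langle H_tu,u\rangle$. With (\ref{Lam}) and the wave equations, this gives the conservation of $E_Z$ and of
$$E=\langle K[A]u,u\rangle+\tfrac12\big(\|A_t\|^2+\|B\|^2+\|\nabla\phi\|^2\big).$$
Since $\langle K[A]u,u\rangle=(1-\gamma)\|D_Au\|^2+\gamma\|\sigma\cdot D_Au\|^2\ge0$, the norms $\|A_t\|$ and $\|B\|$ are bounded. Thus $\|A\|_{H^1}$ grows at most linearly, and it is bounded when $\|A\|\lesssim\|B\|$. The diamagnetic inequality $|\nabla|u||\le|D_Au|$ gives
$$\|D_Au\|^2\le E+C\|B\|\|u\|^{1/2}\|D_Au\|^{3/2}.$$
This bounds $\|D_Au\|$, and then $\|\nabla u\|\le\|D_Au\|+\|A\|_6\|u\|_3$ is bounded too.

For (\ref{Z}) we have $E_Z\ge\|\nabla u\|^2-\frac12\|u\|_4^4+\frac12\|n+|u|^2\|^2$, so a bound on $\|\nabla u\|$ gives one on $\|n\|$. Put $y=\|u\|\|\nabla u\|$ and $y_*=\|Q\|\|\nabla Q\|=\sqrt3\|Q\|^2$. The sharp inequality $\|u\|_4^4\le\frac4{3y_*}\|u\|\|\nabla u\|^3$ of \cite{We} gives
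$$\|u_0\|^2E_Z\ge y^2-\frac{2y^3}{3y_*}.$$
The right side equals $\|Q\|^4$ at $y=y_*$, so $y(t)$ stays below $y_*$. This bounds $\|\nabla u\|$ if $u_0\neq0$. If $u_0=0$, then $u=0$.
\end{proof}

Define the second energy of (\ref{MP}) and of (\ref{Z}), respectively, by
$$E_2=\|u_t\|^2+\tfrac12\|B_t\|^2+\tfrac12\|\curl B\|^2,\qquad E_2=\|u_t\|^2+\tfrac12\|n_t\|^2+\tfrac12\|\nabla n\|^2 .$$

\begin{prop}[second energy]\label{E2}
Let a regular solution satisfy $M(t)\le M$ and $N(t)\le N$ on an interval $I$ with $|I|\le1/N$. Then, with constants depending only on $M$ and $\Omega$,
$$1+E_2(t)\approx N(t)^2,\qquad\int_I\Big|\frac{dE_2}{dt}\Big|dt\lesssim N .$$
\end{prop}

\begin{proof}
By (\ref{Ag}), $\|u\|_\infty$, $\|A\|_\infty$ and $\|Wu\|$ are $O(N(t)^{1/2})$. Since $\Delta u=Wu-iu_t$, the first claim follows.

\emph{System (\ref{Z}).} The wave energy has derivative
$$\int n_t\Delta|u|^2=2\int n_t|\nabla u|^2+2\re\langle n_tu,nu-iu_t\rangle .$$
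The term containing $u_t$ cancels (\ref{ut}), so
$$\frac{dE_2}{dt}=2\int n_t|\nabla u|^2+2\int n_t\,n|u|^2=2\int n_t|\nabla u|^2+O(N^2).$$
Take $e=n_t^2+|\nabla n|^2$. As $\|\Delta|u|^2\|\lesssim N^{3/2}$, we have $\|e\|_*\lesssim N^2+|I|N^{5/2}\lesssim N^2$. Theorem \ref{GradThm}, with $A=0$ and $G=0$, gives
\begin{equation}\label{key}
\int_I\int e^{1/2}|\nabla u|^2\le\Big(\int_I\int e|\nabla u|^2\Big)^{1/2}\Big(\int_I\|\nabla u\|^2\Big)^{1/2}\lesssim N^{3/2}N^{-1/2}=N .
\end{equation}
This proves the second claim for (\ref{Z}).

\emph{System (\ref{MP}).} By (\ref{Ag}) and (\ref{phit}),
$$\|J\|+\|\phi_t\|_6\lesssim N^{1/2},\qquad\|J\|_{H^1}\lesssim N^{3/2},\qquad\|A_{tt}\|\lesssim N .$$

We first check that (\ref{grad}) holds for $u$, although $A$ is not tangent to $\partial\Omega$. Let $\chi$ be the harmonic function of mean zero with $\partial_\nu\chi=A\cdot\nu$; on $\RR^3$ take $\chi=0$. The map $A\mapsto\chi$ is bounded from $X^k$ to $H^{k+1}$ for $k=0,1,2$. The function $\tilde u=e^{-i\chi}u$ solves
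$$i\partial_t\tilde u+D_{A-\nabla\chi}^2\tilde u=(\chi_t-\gamma\sigma\cdot B)\tilde u+\phi\tilde u .$$
The hypotheses of Theorem \ref{GradThm} hold, with $G=\phi\tilde u$ and a larger constant $M$. Moreover $|\nabla u|\le|\nabla\tilde u|+|\nabla\chi||u|\le|\nabla\tilde u|+CN$. Since $|I|N^2\le N$, (\ref{grad}) follows for $u$.

Now $H_t=2iA_t\cdot D_A-\gamma\sigma\cdot B_t+\phi_t$, so (\ref{ut}) gives
$$\frac d{dt}\|u_t\|^2=-2\gamma\im\langle(\sigma\cdot B_t)u,u_t\rangle+O\big(N\|A_t\cdot\nabla u\|+N^2\big).$$
The field part of $E_2$ has derivative $\int B_t\cdot\curl J$. We have
$$|\curl\im(u^*D_Au)|\lesssim|\nabla u|^2+|\nabla A||u|^2+|A||u||\nabla u|,$$
and the last two terms are $O(N)$ in $L^2$. For $s=u^*\sigma u$, write $\curl\curl s=-\Delta s+\nabla\dv s$. The gradient is orthogonal to $B_t$, because $\dv s\in H^1_0$ and $\dv B_t=0$. Hence
$$\int B_t\cdot\curl J=-2\gamma\re\langle(\sigma\cdot B_t)u,\Delta u\rangle+O\Big(\int|B_t||\nabla u|^2+N^2\Big).$$
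Insert $\Delta u=Wu-iu_t$. The terms containing $u_t$ cancel again, and $Wu$ contributes $O(N^2)$. Therefore
$$\Big|\frac{dE_2}{dt}\Big|\lesssim N^2+N\|A_t\cdot\nabla u\|+\int|B_t||\nabla u|^2 .$$
The density $|A_t|^2$ has $\|\cdot\|_*\lesssim1+|I|N\lesssim1$. By (\ref{grad}), $\int_I\|A_t\cdot\nabla u\|\,dt\lesssim|I|^{1/2}N^{1/2}\le1$. The density $e=|B_t|^2+|\curl B|^2$ has $\|e\|_*\lesssim N^2$, so the last term is handled by (\ref{key}).
\end{proof}

\begin{proof}[Proof of Theorems \ref{MPThm} and \ref{ZThm}]
Propositions \ref{LE} and \ref{Uq} give a unique maximal regular solution, which extends as long as $N(t)$ is bounded. Suppose that it exists on $[s,s+\tau]$ and that $M(t)\le M$ there. Let $N$ be the maximum of $N(t)$ on this interval. Cut the interval into at most $N\tau+1$ pieces of length at most $1/N$, and add the estimates of Proposition \ref{E2}:
$$N^2\le C(M)\big(N(s)^2+\tau N^2+N\big).$$
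If $\tau\le1/(2C(M))$, this gives $N\le C'(M)N(s)$. So $N(t)$ grows at most exponentially on any interval where $M(t)\le M$. Both theorems now follow from Proposition \ref{Cons}.
\end{proof}

\section{Reduction to a Lipschitz metric}\label{dbl}
Let $\Omega$ be bounded. Cover $\overline\Omega$ by finitely many charts. In each of them choose a cutoff $0\le\zeta\le1$, in such a way that the relative interiors of the sets $\{\zeta=1\}$ still cover $\overline\Omega$. We describe the boundary charts. In an interior chart the metric is the identity and no reflection is made. For $\Omega=\RR^3$ no cutoff is needed either.

Use normal coordinates, again written $x$, with $x_3$ the distance to $\partial\Omega$. The inverse metric satisfies $g^{33}=1$ and $g^{p3}=0$, where $p,q$ denote indices in $\{1,2\}$. Let $\rho$ be the volume density. We take $\zeta$ independent of $x_3$ near $x_3=0$, and a second cutoff $\zeta'$ equal to $1$ near the support of $\zeta$.

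Modify $g$ outside the support of $\zeta'$, keeping its block form, so that it is smooth on $\{x_3\ge0\}$ and equals the identity outside a compact set. Extend it evenly in $x_3$, as in \cite{An}. The result is Lipschitz on $\RR^3$. The tangential derivatives $\partial_p\nabla g$ remain bounded.

Let $u\in C(I,\DD)\cap C^1(I,L^2)$ solve $i\partial_tu+D_A^2u=F$, with $A\in C(I,H^2)\cap C^1(I,H^1)$ tangent to the boundary. Let $U$ be the odd extension of $\zeta\rho^{1/2}u$, which belongs to $C(I,H^2(\RR^3))$. Extend the covariant components $A_p$ of $\zeta'A$ evenly, and $A_3$ oddly. Since $A_3=0$ on $x_3=0$, the extension has the regularity required in Theorem \ref{LipThm}.

On $x_3>0$, conjugation by $\rho^{1/2}$ turns $D_A^2=\rho^{-1}D_j\rho g^{jk}D_k$ into $L_A$ plus a smooth potential. As $L_A$ commutes with the reflection,
\begin{equation}\label{refl}
i\partial_tU+L_AU=\big(\zeta\rho^{1/2}F+R\big)_{\rm odd},\qquad R=2g^{jk}\partial_j\zeta\,D_k(\rho^{1/2}u)+\omega u,
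\end{equation}
where $\omega$ is smooth and compactly supported. The function $R$ vanishes on $x_3=0$, because $u$, $\partial_pu$ and $\partial_3\zeta$ do. Hence
\begin{equation}\label{Rest}
\|R\|\lesssim\|u\|_{H^1}+\|Au\|,\qquad\|R_{\rm odd}\|_{H^1}\lesssim\|u\|_{H^2}+\|Au\|_{H^1}.
\end{equation}

Densities need no reflection. If $e$ is a density on $\Omega$, use $\zeta\chi$ as a test function in its definition. This shows that $\tilde e=\zeta\rho e$, extended by zero, is a density on $\RR^3$, with flux $\zeta\rho S$ and source $\rho(\zeta h+S\cdot\nabla\zeta)$. For $|I|\le1$ we have $\|\tilde e\|_*\lesssim\|e\|_*$.

\begin{proof}[Proof of Theorem \ref{DomThm}]
Apply Theorem \ref{LipThm} to $\tilde e$ and to the function $U$ built from $w$, with $A=0$. By (\ref{refl}) and (\ref{Rest}), $\KK(U)$ is bounded by a multiple of the bracket in Theorem \ref{DomThm}. Summing over the charts gives the estimate of $\int_I\int e|w|^2$.

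If $\delta$ is smaller than some fixed $\delta_0$, any two points at distance less than $\delta$ lie in the interior of one set $\{\zeta=1\}$. There, distances in the chart are comparable to Euclidean ones, and $|\nabla w|\lesssim|\nabla U|+|w|$. The term $\nabla U$ is controlled by Theorem \ref{LipThm}, with $C\delta$ in place of $\delta$. The other term satisfies $\delta^{-1}\int_{|x-y|<\delta}|w|^2dx\lesssim\|w\|_6^2$. For $\delta\ge\delta_0$ the estimate of the second term is immediate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GradThm}]
Constants may depend on $M$. We denote the even extension of $\zeta'n$ by $n$. Then (\ref{refl}) and (\ref{Rest}) give
\begin{equation}\label{Ueq}
i\partial_tU+L_AU=nU+\tilde G,\qquad\|\tilde G\|_{H^1}\lesssim N,
\end{equation}
and $\|U\|_\infty+\|A\|_\infty\lesssim N^{1/2}$ by (\ref{Ag}). With $L_0=\partial_jg^{jk}\partial_k$ and $A^k=g^{jk}A_j$,
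$$L_A=L_0-2iA^k\partial_k-i(\partial_kA^k)-A^kA_k .$$
The original field is divergence free. So, near the support of $U$, the function $\partial_kA^k$ coincides with the even extension $\vartheta$ of $-A^k\partial_k\rho/\rho$, and $\|\vartheta\|_{H^1}\lesssim1$. Differentiating (\ref{Ueq}) in the sense of distributions gives
\begin{align*}
(i\partial_t+L_A)\partial_lU={}&(\partial_ln)U+n\partial_lU+2i(\partial_lA^k)\partial_kU\\
&+\partial_l\tilde G-\partial_p\big(\partial_lg^{pq}\partial_qU\big)+\partial_l\big(i\vartheta+A^kA_k\big)U .
\end{align*}
Each term on the second line is $O(N)$ in $L^2$. In particular, only a tangential derivative falls on $\partial_lg$, so no measure appears on $x_3=0$.

The term $(\partial_ln)U$ is too large, and we remove it by a normal form correction (compare \cite{Sh}). Let $b_l=(L_0-1)^{-1}\partial_ln$. Elliptic regularity for Lipschitz coefficients gives
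$$\|b\|_{H^1}\lesssim1,\qquad\|b\|_{H^2}+\|b_t\|_{H^1}\lesssim N,\qquad\|b\|_\infty\lesssim N^{1/2}.$$
By (\ref{Ueq}),
\begin{align*}
(i\partial_t+L_A)(b_lU)={}&(\partial_ln)U+2g^{jk}\partial_jb_l\,\partial_kU\\
&+b_l(nU+\tilde G)+\big(i\partial_tb_l+b_l-2iA^k\partial_kb_l\big)U .
\end{align*}
The second line is again $O(N)$ in $L^2$.

Set $v_l=\partial_lU-b_lU$ and $\Gamma=(n,A,\nabla A,\nabla b)$. Then
$$\|\Gamma\|\lesssim1,\qquad\|\Gamma_t\|\lesssim N,\qquad|\nabla U|\le|v|+CN .$$
Subtracting the two equations, we find that $(i\partial_t+L_A)v=f\in C(I,L^2)$, with
$$\|f\|+\|(\curl A)v\|\lesssim N+\||\Gamma|v\| .$$
Furthermore $\|v\|\lesssim1$, $\|Dv\|\lesssim N$, and $\int|A_t||v|^2\le\|A_t\|_3\|v\|_6\|v\|\lesssim N^2$. Since $|I|\le1/N$,
$$\KK(v)\lesssim N+N^{1/2}\Big(\int_I\int|\Gamma|^2|v|^2\Big)^{1/2}.$$
This is finite, because $\Gamma\in C(I,L^3)$ and $v\in C(I,L^6)$.

The density $|\Gamma|^2$ has $\|\cdot\|_*\lesssim1+|I|N\lesssim1$. Theorem \ref{LipThm} then gives $\KK(v)\lesssim N+N^{1/2}\KK(v)^{1/2}$, and so $\KK(v)\lesssim N$. We apply Theorem \ref{LipThm} once more, now to $\tilde e$. Where $\zeta=1$ we have $|\nabla u|\lesssim|v|+N$, so
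$$\int_I\int_{\{\zeta=1\}}e|\nabla u|^2\lesssim\|e\|_*\big(\KK(v)+|I|N^2\big)\lesssim N\|e\|_* .$$
Summing over the charts proves (\ref{grad}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{BS}]
On $\RR^3$ this follows from the Biot--Savart formula, with the Cauchy--Schwarz inequality for $|x-y|\ge1$.

In a boundary chart, let $\beta_j$ be the covariant components of $\zeta\alpha$. Extend $\beta_p$ oddly and $\beta_3$ evenly. Since $\nu\times\alpha=0$, the extension lies in $W^{1,6}(\RR^3)$. With $|\alpha|$ and $|\curl\alpha|$ extended evenly, we have on the support of $\beta$
$$|\partial_j\beta_k-\partial_k\beta_j|\lesssim|\curl\alpha|+|\alpha|,\qquad|g^{jk}\partial_j\beta_k|\lesssim|\alpha| .$$
Fix $x$ with $x_3>0$, and put $g_0=g(x)$. Then
$$g_0^{jk}\partial_j\partial_k\beta_l=g_0^{jk}\partial_j(\partial_k\beta_l-\partial_l\beta_k)+\partial_l\big(g_0^{jk}\partial_j\beta_k\big).$$
Invert the constant coefficient operator on the left, and use $|g_0-g(y)|\lesssim|x-y|$. This gives
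$$|\beta(x)|\lesssim\int_{\operatorname{supp}\beta}\Big(\frac{|\curl\alpha|+|\alpha|}{|x-y|^2}+\frac{|\nabla\beta|}{|x-y|}\Big)dy .$$
The contributions of $|\alpha|$ and $|\nabla\beta|$ are $O(\|\alpha\|_{H^1})$, by H\"older's and Sobolev's inequalities. A point $y$ with $y_3<0$ is farther from $x$ than its mirror image, so the lemma follows. Interior charts are treated in the same way, without reflection.
\end{proof}

\section{Morawetz inequality for the Schr\"odinger operator with a Lipschitz metric}\label{Lip}
We now prove Theorem \ref{LipThm}. Constants depend only on $c_0$. We may take $v$ scalar, since the estimate can be summed over components. The plan is to build a multiplier from the regularized metric, prove a differential inequality for each center $y$, and integrate it against $e$.

\subsection{Preliminaries}
We may assume that $v$ is smooth in $x$. Indeed, let $v_\epsilon$ be the mollification of $v$ in space. By Friedrichs' lemma, the commutator of the mollifier with $\partial_jg^{jk}\partial_k$, applied to $v$, tends to $0$ in $L^2(I\times\RR^3)$. The remaining part of $L_A$ is bounded from $H^1$ to $L^2$. So $(i\partial_t+L_A)v_\epsilon\to f$ in $L^2(I\times\RR^3)$, and $\KK(v_\epsilon)\to\KK(v)$.

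We shall use Hardy's inequality together with the diamagnetic inequality:
\begin{equation}\label{Hardy}
\big\||x-y|^{-1}v\big\|\le2\|Dv\|\qquad\text{for all }y .
\end{equation}

\subsection{The regularized metric and the multiplier}
Let $g_\delta$ be the convolution of $g$ with a smooth probability density supported in the ball of radius $\delta$. It obeys the same bounds as $g$, and $|g-g_\delta|\lesssim\delta$. Define
$$a(x,y)=\big(\delta^2+g_\delta(y)^{-1}(x-y)\cdot(x-y)\big)^{1/2},\qquad X(x,y)=\frac{x-y}{a(x,y)} .$$
Then $a\approx\delta+|x-y|$, and
\begin{equation}\label{Xest}
\begin{gathered}
|g(x)-g_\delta(y)|\lesssim a,\qquad|X|\lesssim1,\qquad|\nabla_xX|\lesssim a^{-1},\\
|\nabla_x^2X|\lesssim a^{-2},\qquad|\nabla_yX|\lesssim1+a^{-1}.
\end{gathered}
\end{equation}

Fix $y$, and put $g_0=g_\delta(y)$ and $z=g_0^{-1/2}(x-y)$. In the variable $z$ we have $a=(\delta^2+|z|^2)^{1/2}$, and $X$ becomes $\nabla_za$. The formulas $\nabla_z^2a\ge\delta^2a^{-3}$ and $\Delta_z^2a=-15\delta^4a^{-7}$ give, for $\xi\in\mathbb C^3$,
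\begin{equation}\label{pos}
\re\big(g_0^{jk}\partial_jX^l\,\xi_l\bar\xi_k\big)\ge c\,\delta^2a^{-3}|\xi|^2,\qquad-g_0^{jk}\partial_j\partial_k\dv X=15\,\delta^4a^{-7}.
\end{equation}
Here and below, derivatives without a label act on $x$.

\subsection{The differential inequality}
Define
$$\mathcal M(t,y)=\im\int X^l(x,y)\,D_lv(t,x)\,\overline{v(t,x)}\,dx .$$
This function is $C^1$, and bounded with its first derivatives. By (\ref{Hardy}) and (\ref{Xest}),
\begin{equation}\label{Mest}
|\mathcal M|\lesssim\|v\|\|Dv\|,\qquad|\nabla_y\mathcal M|\lesssim\|v\|\|Dv\|+\|Dv\|^2 .
\end{equation}

\begin{lem}\label{mono}
Let $\mathcal R(t)$ be the integrand of the time integral in $\KK(v)$. Then for all $t$ and $y$,
$$\partial_t\mathcal M(t,y)\ge c\int_{|x-y|<\delta}\big(\delta^{-3}|v|^2+\delta^{-1}|Dv|^2\big)dx-C\mathcal R(t).$$
\end{lem}

\begin{proof}
The operator $T=X^lD_l+\frac12\dv X$ is skew-symmetric, and $\mathcal M=\langle-iTv,v\rangle$. The equation gives
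$$\partial_t\mathcal M=-2\re\langle Tv,L_Av\rangle+2\re\langle Tv,f\rangle-\int X\cdot A_t\,|v|^2 .$$
Since $\|Tv\|\lesssim\|Dv\|$ by (\ref{Hardy}), the last two terms are $O(\mathcal R)$.

Let $F_{jl}=\partial_jA_l-\partial_lA_j$, so that $[D_j,D_l]=-iF_{jl}$. Integration by parts, with one derivative on $g$, gives
\begin{align*}
-2\re\langle Tv,L_Av\rangle={}&2\re\int g^{jk}D_j(Tv)\overline{D_kv}\\
={}&2\re\int g^{jk}\partial_jX^l\,D_lv\,\overline{D_kv}+\frac12\int g^{jk}\partial_j(\dv X)\,\partial_k|v|^2\\
&-\int X^l\partial_lg^{jk}\,D_jv\,\overline{D_kv}+2\im\int g^{jk}X^lF_{jl}\,v\,\overline{D_kv}.
\end{align*}
The last line is $O(\mathcal R)$. In the line before it, replace $g(x)$ by $g_0$. By (\ref{Xest}) and (\ref{Hardy}), the error is at most
$$C\int\big(|Dv|^2+a^{-1}|v||Dv|\big)\lesssim\|Dv\|^2 .$$
After one more integration by parts, (\ref{pos}) bounds the two resulting terms from below by
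$$c\int\big(\delta^2a^{-3}|Dv|^2+\delta^4a^{-7}|v|^2\big)dx .$$
As $a\approx\delta$ for $|x-y|<\delta$, the lemma follows.
\end{proof}

\subsection{Integration against the density}
\begin{proof}[Proof of Theorem \ref{LipThm}]
Take $\chi=\mathcal M$ in the definition of a density. By (\ref{Mest}) and $|I|\le1$,
$$\int_I\int e\,\partial_t\mathcal M=\Big[\int e\mathcal M\Big]_{t_0}^{t_1}-\int_I\int\big(S\cdot\nabla_y\mathcal M+h\mathcal M\big)\lesssim\|e\|_*\KK(v).$$
Since $e\ge0$, Lemma \ref{mono} gives
$$\int_I\iint_{|x-y|<\delta}e(t,y)\big(\delta^{-3}|v(t,x)|^2+\delta^{-1}|Dv(t,x)|^2\big)\lesssim\|e\|_*\KK(v).$$
For fixed $\delta$, this inequality survives the removal of the mollification. Its second term is the second term of the theorem. In the first term, let $\delta\to0$ and use Lebesgue's differentiation theorem and Fatou's lemma.
\end{proof}

Our results concern regular solutions. The constants in Proposition \ref{Uq} depend on the regular norms, and we do not know whether solutions of (\ref{MP}) or (\ref{Z}) with only finite energy are unique on a bounded domain of $\RR^3$.

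\end{document}
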